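# The complex Monge–Ampère equation with bounded log-density: Sobolev regularity and the Chen–Cheng conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ solve $(\omega+i\partial\bar\partial u)^n=e^F\omega^n$ on a compact Kähler manifold of dimension $n\ge2$. We prove that if $F$ is merely bounded, then $u\in W^{2,1+\varepsilon}\cap C^{2/n+\varepsilon}$, where $\varepsilon>0$ depends only on $n$ and the bound for $F$. Both thresholds, $1$ and $2/n$, are sharp. In particular, the $C^{1,\alpha}$ estimate conjectured by Chen and Cheng holds on every compact Kähler surface and fails on every compact Kähler manifold of dimension at least three. If $F$ is continuous, then $u\in W^{2,p}$ for all $p<\infty$, in every dimension.

## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of dimension $n\ge 2$, and write $\omega_u=\omega+i\partial\bar\partial u$. Given $F\in L^\infty(X)$ with $\int_Xe^F\omega^n=\int_X\omega^n$, let $u$ be the bounded $\omega$-plurisubharmonic solution of
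$$
\omega_u^n=e^F\omega^n,\qquad \sup_Xu=0. \tag{1.1}
$$

For strictly convex solutions of the real equation $\det D^2u=e^F$, the following results are classical.

- If $F$ is bounded, then $u\in C^{1,\alpha}$ (Caffarelli [C2]) and $u\in W^{2,1+\varepsilon}$ (De Philippis–Figalli [DF], De Philippis–Figalli–Savin [DFS], Schmidt [S]).
- If $F$ is continuous, then $u\in W^{2,p}$ for all $p<\infty$ (Caffarelli [C1]).
- If $F\in C^\alpha$, then $u\in C^{2,\alpha}$ [C1].

The proofs rely on the convex geometry of sections, which is not available for plurisubharmonic functions. Chen and Cheng [CC, Conjecture 1.1] asked whether (1.1) has a $C^{1,\alpha}$ estimate when $F$ is only bounded, and a $C^{2,\alpha}$ estimate when $F\in C^\alpha$.

### Previous results

Li, Wang and Zheng [LWZ] recently proved the second half of this conjecture. Much less was known for rougher $F$.

For bounded $F$, Hölder continuity is due to Kołodziej [K3]. Demailly, Dinew, Guedj, Pham, Kołodziej and Zeriahi [D+] obtained every exponent below $2/(n+1)$. The best known result is that of Hu and Zhou [HZ], also announced by McCleerey. It treats $L^p$ densities, and for bounded $F$ it gives every exponent **below** $2/n$. It does not give a gradient bound in any dimension $n\ge2$.

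For continuous $F$, Chen and Cheng [CC] proved a gradient bound under a square-Dini condition. Cheng and Xu [CX] proved a local $W^{2,p}$ estimate for small perturbations of the standard solution on a ball. I know of no earlier $W^{2,p}$ estimate for (1.1), for any $p>1$, that assumes only that $F$ is bounded or continuous.

### New results

For $1\le\beta<2$, we write $C^\beta$ for $C^{1,\beta-1}$.

**Theorem 1.** *Let $\delta>0$, and suppose that $F_0\le F\le F_0+\delta$ almost everywhere, where $F_0$ is continuous. Put*
$$
\varepsilon=c_n\,\delta^{-1/2}e^{-250\delta},\qquad \gamma=\frac1{n-1}+\varepsilon,
$$
*where $c_n>0$ is a suitable dimensional constant. Then the solution of (1.1) satisfies*
$$
\|u\|_{W^{2,1+\varepsilon}}+\|\operatorname{tr}_{\omega_u}\omega\|_{L^{1+\varepsilon}}\le C \tag{1.2}
$$
*and*
$$
\|u\|_{C^\beta}\le C_\beta\qquad\text{for all }\ 0<\beta<\frac{2\gamma}{1+\gamma}. \tag{1.3}
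$$
*The constants depend only on $(X,\omega)$, $\delta$, $\|F_0\|_\infty$ and the modulus of continuity of $F_0$, and in (1.3) also on $\beta$.*

Note that $2\gamma/(1+\gamma)>2/n$. For bounded $F$ we may take $F_0$ constant. For continuous $F$ we may take $F_0=F$ and $\delta$ arbitrarily small, which makes $\varepsilon$ arbitrarily large. This gives the following.

**Corollary 2.**

*(a) For each $K$ there is $\alpha=\alpha(n,K)>0$ such that $|F|\le K$ implies*
$$
\|u\|_{W^{2,1+\alpha}}+\|u\|_{C^{2/n+\alpha}}\le C(X,\omega,K).
$$
*In particular, $\|u\|_{C^{1,\alpha}}\le C(X,\omega,K)$ when $n=2$.*

*(b) If $F$ is continuous, then $u\in W^{2,p}$ and $\operatorname{tr}_{\omega_u}\omega\in L^p$ for all $p<\infty$. In particular, $u\in C^{1,\alpha}$ for all $\alpha<1$.*

Neither threshold in (a) can be raised.

**Theorem 3.**

*(a) On every compact Kähler manifold of dimension $n\geq 2$, and for every $\beta\in(2/n,2)$, there is a bounded $F$, smooth outside one point, for which $u\notin C^\beta$. There are also smooth, uniformly bounded $F_j$ whose solutions satisfy $\|u_j\|_{C^\beta}\to\infty$.*

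*(b) For every $n\ge2$ and $p>1$, there is a bounded $F$ on a flat complex $n$-torus for which $u\notin W^{2,p}$.*

Corollary 2(a) and Theorem 3(a) settle the remaining half of the Chen–Cheng conjecture. It is true for $n=2$. For $n\ge3$ even the gradient estimate is false.

### Method

The starting point is Lyu's argument for the real $\sigma_2$ equation [L1, L2], which builds on an auxiliary problem of Chen, Zhou and Zhu (see [L2]). One solves a second equation whose density is switched to a smooth one wherever the trace of its own solution is large. Comparing the two solutions then controls the tails of the original trace. Lyu later treated real $k$-Hessian equations [L4]. He also proved $W^{2,1+\varepsilon}$ and $C^{1,\alpha}$ estimates for $\sigma_2$ in [L3], which uses a logarithmic cutoff as we do.

We add three ingredients.

1. The quadratic identity of [L2] is replaced by the pointwise identities (4.2) and (4.3), which hold in every dimension.
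2. We prove the tail inequality for every resolvent measure of $\omega_u$, as well as for its volume. This gives an approximation rate in the sup norm, and hence a Hölder exponent above $2/n$.
3. We also truncate the trace of the inverse metric. This supplies a substitute for strict convexity and makes the exponents independent of $(X,\omega)$.

## 2. Notation and quoted results

A *Kähler potential* is a smooth function $v$ with $\omega_v>0$. We write $\Delta=\operatorname{tr}_\omega i\partial\bar\partial$ and $\Delta_v=\operatorname{tr}_{\omega_v}i\partial\bar\partial$, and set
$$
\tau_+(v)=\log\operatorname{tr}_\omega\omega_v,\qquad \tau_-(v)=\log\operatorname{tr}_{\omega_v}\omega .
$$
Besides linear elliptic theory, we use the following facts.

**(F1) Solvability** [A, Y, K1, K2, K3]. For smooth $b$, the equation $\omega_v^n=e^{v+b}\omega^n$ is solved by a Kähler potential. Equation (1.1) has a unique bounded solution, which is a Kähler potential if $F$ is smooth. This solution satisfies $\|u\|_{C^{\alpha_0}}\le C$, where $\alpha_0>0$ and $C$ depend only on $(X,\omega)$ and a bound for $\|F\|_\infty$.

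Consequently, if $F_j\to F$ in $L^1$ with a uniform bound, then the solutions converge uniformly. This follows from the Arzelà–Ascoli theorem, the continuity of the Monge–Ampère operator under uniform limits, and uniqueness.

**(F2) The Aubin–Yau and Chern–Lu inequalities** ([A, Y]; [JMR, Proposition 7.1]). There is $B_0=B_0(X,\omega)$ such that every Kähler potential satisfies
$$
\Delta_v\tau_+(v)\ge-\frac{\operatorname{tr}_\omega\operatorname{Ric}(\omega_v)}{\operatorname{tr}_\omega\omega_v}-B_0\operatorname{tr}_{\omega_v}\omega .
$$
At any point where $\operatorname{Ric}(\omega_v)\ge-\omega_v-B\omega$ with $B\geq0$, it also satisfies
$$
\Delta_v\tau_-(v)\ge-1-(B+B_0)\operatorname{tr}_{\omega_v}\omega .
$$

**(F3) The Evans–Krylov–Caffarelli estimate for complex Hessians** (a special case of [TWWY, Theorem 1.2]). Let $\mathcal E$ be a compact convex set of Hermitian matrices. Let $\mathcal G(x,A)$ be smooth near $\overline B_1\times\mathcal E$, and uniformly elliptic and concave in $A\in\mathcal E$. Suppose that $\varphi\in C^2(B_1)$, $(\varphi_{i\bar j})\in\mathcal E$ and $\mathcal G(x,\varphi_{i\bar j})=f$. Then $\|\varphi\|_{C^{2,\alpha}(B_{1/2})}\le C$. Here $\alpha>0$ and $C$ depend only on $n$, $\mathcal E$, the ellipticity constants, and bounds for $\|\mathcal G\|_{C^2}$, $\|f\|_{C^1}$ and $\|\varphi\|_\infty$.

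## 3. The truncated equation

In Sections 3 and 4, fix $\kappa>0$ and smooth functions $H,b$ with
$$
0\le\theta:=H-b\le\kappa .
$$
The symbol $\tau$ stands for either $\tau_+$ or $\tau_-$.

Fix a smooth nondecreasing function $\eta_0$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, with $|\eta_0'|,|\eta_0''|\le5$. Put
$$
\ell=20(\kappa+\sqrt\kappa),\qquad \eta(t)=\eta_0(t/\ell).
$$
Then
$$
0\le\theta\eta'\le\tfrac14,\qquad \theta|\eta''|\le\tfrac14,\qquad \frac{\ell^2}{2+\ell}\ge\kappa. \tag{3.1}
$$

For $s\in\mathbb R$, consider the equation
$$
\log\frac{\omega_v^n}{\omega^n}=v+H-\theta\,\eta\big(\tau(v)-s\big). \tag{3.2}
$$
Its right side equals $v+H$ where $\tau(v)\le s$, and equals $v+b$ where $\tau(v)\ge s+\ell$.

**Lemma 4.** *Fix a number $\theta\in[0,\kappa]$. On positive Hermitian matrices, let $\tau_\pm(A)=\log\operatorname{tr}A^{\pm1}$ and*
$$
\mathcal G(A)=\log\det A+\theta\,\eta(\tau(A)-s).
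$$
*Then $\mathcal G$ is concave, and for $B\ge0$,*
$$
\tfrac34\operatorname{tr}(A^{-1}B)\le D\mathcal G(A)[B]\le\tfrac54\operatorname{tr}(A^{-1}B).
$$

*Proof.* For Hermitian $B$, let $|B|_A$ be the Frobenius norm of $A^{-1/2}BA^{-1/2}$. Then $\pm B\le|B|_AA$ and $0\le BA^{-1}B\le|B|_A^2A$. Direct differentiation gives
$$
D\tau_+[B]=\frac{\operatorname{tr}B}{\operatorname{tr}A},\qquad D^2\tau_+[B,B]=-(D\tau_+[B])^2,
$$
$$
D\tau_-[B]=-\frac{\operatorname{tr}(A^{-1}BA^{-1})}{\operatorname{tr}A^{-1}},\qquad
D^2\tau_-[B,B]=\frac{2\operatorname{tr}(A^{-1}BA^{-1}BA^{-1})}{\operatorname{tr}A^{-1}}-(D\tau_-[B])^2 .
$$
In both cases $|D\tau[B]|\le|B|_A$ and $D^2\tau[B,B]\le2|B|_A^2$. Since $D^2\log\det[B,B]=-|B|_A^2$, (3.1) gives
$$
D^2\mathcal G[B,B]\le\big(-1+\theta|\eta''|+2\theta\eta'\big)|B|_A^2\le0 .
$$
If $B\ge0$, then $|B|_A\le\operatorname{tr}(A^{-1}B)$. Together with (3.1), this gives the bounds for $D\mathcal G$. ∎

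The next estimate involves no derivatives of $H$.

**Lemma 5.** *Let $v$ be a Kähler potential solving (3.2). Then $\|v\|_\infty\le\|b\|_\infty+\kappa$. Moreover, if $\psi$ is smooth and $\omega_\psi\ge m\omega$ for some $m>0$, then*
$$
\max_X\tau(v)\le\max\{s+\ell,\ s_1\}+\frac Lm\operatorname{osc}(v-\psi). \tag{3.3}
$$
*Here $L$ depends only on $(X,\omega)$ and $\|b\|_{C^2}$, while $s_1$ depends only on these data, $\kappa$ and $m$.*

*Proof.* At a maximum of $v$, equation (3.2) gives $v+b\le0$. At a minimum it gives $v+H\ge0$. This proves the first claim.

On the open set $U=\{\tau(v)>s+\ell\}$ we have $\omega_v^n=e^{v+b}\omega^n$, so
$$
\operatorname{Ric}(\omega_v)=\operatorname{Ric}(\omega)+\omega-i\partial\bar\partial b-\omega_v .
$$
Thus $-\omega_v-B\omega\le\operatorname{Ric}(\omega_v)\le B\omega$ on $U$, with $B=B(X,\omega,\|b\|_{C^2})$. By (F2) and the inequality $(\operatorname{tr}_\omega\omega_v)(\operatorname{tr}_{\omega_v}\omega)\ge n^2$, either choice of $\tau$ satisfies
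$$
\Delta_v\tau(v)\ge-1-(L-1)\operatorname{tr}_{\omega_v}\omega\quad\text{on }U,\qquad L:=B+B_0+1.
$$

Let $x_0$ be a maximum point of $Q=\tau(v)-\frac Lm(v-\psi)$, and suppose that $x_0\in U$. Since $\Delta_v(\psi-v)\ge m\operatorname{tr}_{\omega_v}\omega-n$, at $x_0$ we have
$$
0\ge\Delta_vQ\ge\operatorname{tr}_{\omega_v}\omega-1-\frac{nL}m .
$$
This bounds $\tau_-(v)(x_0)$ from above. It also bounds $\tau_+(v)(x_0)$, because on $U$
$$
\operatorname{tr}_\omega\omega_v\le e^{v+b}(\operatorname{tr}_{\omega_v}\omega)^{n-1}.
$$
Hence $\tau(v)(x_0)\le\max\{s+\ell,s_1\}$, whether or not $x_0\in U$. Now (3.3) follows from $Q\le Q(x_0)$. ∎

**Lemma 6.** *For every $s$, equation (3.2) is solved by a Kähler potential.*

*Proof.* We use the continuity method. For $0\le t\le1$, replace $(H,\theta)$ by $(b+t\theta,t\theta)$, keeping $b,\kappa,\eta,s$ fixed. At $t=0$ a solution exists by (F1).

By Lemma 4, the linearization at a solution has the form $a^{i\bar j}\partial_i\partial_{\bar j}-1$ with $(a^{i\bar j})>0$. It is therefore an isomorphism $C^{2,\alpha}\to C^\alpha$. Solutions of class $C^{2,\alpha}$ with $\omega_v>0$ are smooth by Schauder theory. This proves openness.

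Lemma 5 with $\psi=0$ and $m=1$ bounds $|v|$ and bounds $\tau(v)$ from above, uniformly in $t$. The equation bounds $\omega_v^n/\omega^n$ above and below. For either choice of $\tau$, it follows that $C^{-1}\omega\le\omega_v\le C\omega$. In particular $\Delta v$ is bounded, and hence so is $\|v\|_{C^1}$.

By Lemma 4, (F3) applies to local potentials of $\omega_v$, with right side $v+b+t\theta$. It gives a $C^{2,\alpha}$ bound, and Schauder theory then bounds all derivatives, uniformly in $t$. This proves closedness. ∎

The higher-order bounds in this proof depend on $s$ and on derivatives of $H$. They are not used again. For each $s$, we fix a solution $v_s$ of (3.2).

## 4. Comparison and self-improvement

In this section $u$ is a Kähler potential satisfying
$$
\log\frac{\omega_u^n}{\omega^n}=u+H .
$$
Put
$$
T=\tau(u),\qquad \phi(y)=e^y-1-y\ge0,\qquad
\sigma=\begin{cases}1/(n-1)&\text{if }\tau=\tau_+,\\ 1&\text{if }\tau=\tau_-.\end{cases}
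$$

Let $\mu$ be the probability measure proportional to $\omega_u^n$. The operator $1-\Delta_u$ is invertible on $C^\infty(X)$. Its inverse fixes constants and, by the maximum principle, preserves nonnegativity. So for each $x\in X$ there is a Borel probability measure $\nu_x$, the *resolvent measure*, such that
$$
g(x)=\int_X(1-\Delta_u)g\;d\nu_x\qquad\text{for all }g\in C^\infty(X).
$$
We need no further information about $\nu_x$.

**Lemma 7.** *Suppose that $\tau(v_s)\le s+a$ on $X$, where $a\ge0$. Put $t=(T-s-a-\kappa)_+$. Then $v_s\ge u$, and for every $x\in X$,*
$$
(v_s-u)(x)+\int_X\phi(\sigma t)\,d\nu_x\le\kappa\,\nu_x\{T>s-\ell\}. \tag{A}
$$
*Moreover,*
$$
\int_X\phi(t)\,d\mu\le\kappa e^{2\kappa}\,\mu\{T>s-\ell\}. \tag{B}
$$

*Proof.* Write $v=v_s$, $w=v-u$ and $E=\theta\,\eta(\tau(v)-s)$, so that $0\le E\le\kappa$. Let $e^{y_1}\le\dots\le e^{y_n}$ be the eigenvalues of $\omega_v$ with respect to $\omega_u$.

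*Step 1: two identities.* Subtracting the equations for $v$ and $u$ gives $\sum y_i=w-E$. At a minimum of $w$ all $y_i\ge0$, and at a maximum all $y_i\le0$. Hence
$$
0\le w\le\kappa,\qquad \Big|\sum_i y_i\Big|\le\kappa\qquad\text{on }X. \tag{4.1}
$$
Since $\Delta_uw=\sum(e^{y_i}-1)$ and $\Delta_vw=\sum(1-e^{-y_i})$, we obtain
$$
(1-\Delta_u)w=E-\sum_i\phi(y_i), \tag{4.2}
$$
$$
(1-\Delta_v)w=E+\sum_i\phi(-y_i). \tag{4.3}
$$
Also, $e^{y_1}\omega_u\le\omega_v\le e^{y_n}\omega_u$ gives
$$
y_1\le\tau_+(v)-\tau_+(u)\le y_n,\qquad -y_n\le\tau_-(v)-\tau_-(u)\le-y_1. \tag{4.4}
$$

*Step 2: points where $T\le s-\ell$.* We claim that the right side of (4.2) is nonpositive at such a point. This is clear if $E=0$. Otherwise $\tau(v)>s\geq T+\ell$, so by (4.4) some $|y_i|\ge\ell$. Then
$$
\phi(y_i)\ge\phi(-\ell)\ge\frac{\ell^2}{2+\ell}\ge\kappa\ge E.
$$
Here we used $e^{-\ell}\ge(2-\ell)/(2+\ell)$ and (3.1).

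*Step 3: points where $t>0$.* At such a point $\tau(v)-T\le-t-\kappa$. If $\tau=\tau_-$, then (4.4) gives $y_n\ge t$. If $\tau=\tau_+$, then (4.4) gives
$$
y_1\le-t-\kappa. \tag{4.5}
$$
In that case $y_2+\dots+y_n\ge t$ by (4.1), so $y_n\ge t/(n-1)$. In both cases $\phi(y_n)\ge\phi(\sigma t)$.

*Step 4: integration.* Steps 2 and 3 turn (4.2) into the pointwise inequality
$$
(1-\Delta_u)w+\phi(\sigma t)\le\kappa\,\mathbf 1_{\{T>s-\ell\}}\qquad\text{on }X. \tag{4.6}
$$
Integrating against $\nu_x$ gives (A). Integrating against $\mu$, and using $\int\Delta_uw\,d\mu=0$, gives
$$
\int w\,d\mu+\int\phi(\sigma t)\,d\mu\le\kappa\,\mu\{T>s-\ell\}. \tag{4.7}
$$
If $\tau=\tau_-$, then $\sigma=1$, and (4.7) implies (B).

If $\tau=\tau_+$, then (4.3) and (4.5) give $\phi(t)\le(1-\Delta_v)w$ on $X$. Therefore $\int\phi(t)\,\omega_v^n\le\int w\,\omega_v^n$. By (4.1), $e^{-\kappa}\omega_u^n\le\omega_v^n\le e^\kappa\omega_u^n$. Hence
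$$
\int\phi(t)\,d\mu\le e^{2\kappa}\int w\,d\mu,
$$
and (B) follows from (4.7). ∎

After the nonnegative term $v_s-u$ is dropped, (A) and (B) involve only $T$. Such inequalities improve themselves, as in Gehring's lemma [G].

**Lemma 8.** *Let $\nu$ be a probability measure and $T$ a bounded measurable function. Let $\lambda,k,h>0$, and suppose that*
$$
\int\phi\big(\lambda(T-r-h)_+\big)\,d\nu\le k\,\nu\{T>r\}\qquad\text{for all }r\ge r_0 .
$$
*If $q>\lambda$ and $4kq(q-\lambda)e^{qh}\le\lambda^2$, then $\int e^{qT}d\nu\le C(\lambda,q,h,r_0)$.*

*Proof.* We have
$$
I:=\int_0^\infty e^{-qt}\phi(\lambda t)\,dt=\frac{\lambda^2}{q^2(q-\lambda)}\ge\frac{4k}qe^{qh}.
$$
Choose $t_0=t_0(\lambda,q)$ so that the integral over $[0,t_0]$ is at least $I/2$. Put $R=r_0+h+t_0$. At a point where $T\ge R$,
$$
\int_{r_0}^\infty e^{qr}\phi\big(\lambda(T-r-h)_+\big)\,dr\ge\frac I2e^{q(T-h)}\ge\frac{2k}qe^{qT}.
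$$
Multiply the hypothesis by $e^{qr}$ and integrate over $r\ge r_0$. Tonelli's theorem gives
$$
\frac{2k}q\int_{\{T\ge R\}}e^{qT}d\nu\le\frac kq\int e^{qT}d\nu .
$$
These integrals are finite because $T$ is bounded. Hence
$$
\int e^{qT}d\nu\le2\int_{\{T<R\}}e^{qT}d\nu\le2e^{qR}. \qquad ∎
$$

**Proposition 9.** *Let $a\ge0$, and suppose that $\tau(v_s)\le s+a$ for all $s\ge s_0$. Put $h=\ell+a+\kappa$, and let $\varepsilon>0$ satisfy*
$$
4\kappa e^{2\kappa}\,\varepsilon(1+\varepsilon)\,e^{(1+\varepsilon)h}\le(n-1)^{-2}. \tag{4.8}
$$
*Then*
$$
\int_Xe^{(1+\varepsilon)\tau(u)}d\mu\le C,\qquad\text{and}\qquad 0\le v_s-u\le Ce^{-(\sigma+\varepsilon)s}\quad\text{for }s\ge s_0,
$$
*where $C$ depends only on $n,\kappa,a,s_0,\varepsilon$.*

*Proof.* We apply Lemma 8 with $r=s-\ell$ and $k=\kappa e^{2\kappa}$. For the first estimate, use (B) with $\lambda=1$ and $q=1+\varepsilon$.

For the second, use (A) with $\lambda=\sigma$ and $q=\sigma+\varepsilon$. The condition on $q$ follows from (4.8), since $1/(n-1)\le\sigma\le1$. We obtain $\int e^{qT}d\nu_x\le C$ for every $x$. Now use (A) again, together with Chebyshev's inequality:
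$$
(v_s-u)(x)\le\kappa\,\nu_x\{T>s-\ell\}\le C\kappa\,e^{-q(s-\ell)}. \qquad ∎
$$

Whatever the values of $\kappa$ and $a$, condition (4.8) holds for all sufficiently small $\varepsilon>0$.

## 5. Proof of Theorem 1

Call a constant *uniform* if it depends only on the data listed in Theorem 1. In Steps 1–4 we assume that $F$ is smooth and that
$$
F_0-\tfrac14\delta\le F\le F_0+\tfrac54\delta. \tag{5.1}
$$
Put $H=F-u$, so that $\log(\omega_u^n/\omega^n)=u+H$. By (F1), $u$ has a uniform Hölder bound. In particular $|H|\le K$ for a uniform $K\ge1$.

**Step 1: approximation by strictly positive forms.** Apply Sections 3 and 4 with $b=-K$, $\kappa=2K$ and $\tau=\tau_-$. Denote the solution of (3.2) with parameter $r$ by $\psi_r$.

Lemma 5, with $\psi=0$ and $m=1$, gives uniform constants $a_0,r_0$ such that $\tau_-(\psi_r)\le r+a_0$ for $r\ge r_0$. Proposition 9 then gives a uniform $\varepsilon_0>0$ such that, for $r\ge r_0$,
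$$
\omega_{\psi_r}\ge m_r\,\omega,\qquad m_r:=e^{-r-a_0},\qquad 0\le\frac{\psi_r-u}{m_r}\le Ce^{-\varepsilon_0r}. \tag{5.2}
$$

**Step 2: a trace bound with a universal constant.** The function $F_0-u$ has a uniform bound and a uniform modulus of continuity. By mollification, choose a smooth $b$ with a uniform $C^2$ bound such that
$$
F_0-u-\tfrac12\delta\le b\le F_0-u-\tfrac14\delta .
$$
By (5.1), $0\le H-b\le\kappa:=2\delta$. From now on, $\ell$, $L$ and $v_s$ refer to this $b$ and $\kappa$, and to either choice of $\tau$.

Lemma 5 with $\psi=0$, followed by Proposition 9, gives
$$
0\le v_s-u\le Ce^{-\sigma s} \tag{5.3}
$$
for all $s$ above a uniform threshold.

By (5.2), we can fix a uniform $r$ such that
$$
\frac L{m_r}\operatorname{osc}(\psi_r-u)\le\frac\ell2.
$$
Let $s_1$ be the constant of Lemma 5 for $m=m_r$. By (5.3), there is a uniform $s_0\ge s_1$ such that
$$
\frac L{m_r}\operatorname{osc}(v_s-u)\le\frac\ell2\qquad\text{for }s\ge s_0.
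$$
Apply Lemma 5 once more, now with $\psi=\psi_r$. It gives
$$
\tau(v_s)\le s+2\ell\qquad\text{for }s\ge s_0. \tag{5.4}
$$

**Step 3: the exponent.** We check (4.8) for $\kappa=2\delta$, $a=2\ell$ and
$$
\varepsilon=c_n\delta^{-1/2}e^{-250\delta},\qquad c_n=e^{-84}(n-1)^{-2}.
$$
These constants are not optimized. We have
$$
h=3\ell+\kappa\le160(\delta+\sqrt\delta)\le240\delta+80.
$$
Since $1+\sqrt\delta\le2e^\delta$, we also have
$$
\varepsilon h\le320c_n\le1,\qquad \delta\varepsilon(1+\varepsilon)\le2c_ne^{-249\delta}.
$$
So the left side of (4.8) is at most $16e^{81}c_n\le(n-1)^{-2}$, as required.

Apply Proposition 9 for both choices of $\tau$. Since $\mu$ is uniformly comparable to $\omega^n$, we get
$$
\|n+\Delta u\|_{L^{1+\varepsilon}}+\|\operatorname{tr}_{\omega_u}\omega\|_{L^{1+\varepsilon}}\le C .
$$
The Calderón–Zygmund estimate for $\Delta$ now gives (1.2).

**Step 4: the Hölder estimate.** Take $\tau=\tau_+$. By (5.4) and Proposition 9,
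$$
\|\Delta v_s\|_\infty\le Ce^s,\qquad \|v_s-u\|_\infty\le Ce^{-\gamma s}\qquad\text{for }s\ge s_0.
$$
Rescaled interior $W^{2,p}$ estimates for $\Delta$ give, for smooth $g$, $0<\beta<2$ and $0<R\le1$,
$$
\|g\|_{C^\beta}\le C_\beta\big(R^{-\beta}\|g\|_\infty+R^{2-\beta}\|\Delta g\|_\infty\big).
$$
Apply this to $g_j=v_{s_0+j+1}-v_{s_0+j}$ with $R=e^{-(1+\gamma)j/2}$. We get
$$
\|g_j\|_{C^\beta}\le C_\beta\exp\Big[\Big(\frac{\beta(1+\gamma)}2-\gamma\Big)j\Big].
$$
This is summable when $\beta<2\gamma/(1+\gamma)$. The same inequality with $R=1$ bounds $\|v_{s_0}\|_{C^\beta}$. Since $u=v_{s_0}+\sum_{j\ge0}g_j$, estimate (1.3) follows.

**Step 5: general $F$.** Let $F_j=e^{\Delta/j}F+c_j$, where the constants $c_j\to0$ restore the normalization. The heat semigroup preserves order, and $e^{\Delta/j}F_0\to F_0$ uniformly. Hence $F_j$ satisfies (5.1) for large $j$, and $F_j\to F$ in $L^1$.

By (F1), the solutions $u_j$ converge uniformly to $u$. The bounds in $C^\beta$ and $W^{2,1+\varepsilon}$ pass to the limit, and $\omega_{u_j}\to\omega_u$ weakly in $L^{1+\varepsilon}$.

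The function $A\mapsto(\operatorname{tr}A^{-1})^{1+\varepsilon}$, extended by $+\infty$ outside the positive cone, is convex and lower semicontinuous. Its integral is therefore weakly lower semicontinuous. So the bound for $\operatorname{tr}_{\omega_u}\omega$ also passes to the limit. ∎

## 6. Proof of Theorem 3

We use a regularized maximum $\widetilde\max$. This is a smooth convex function of two variables, nondecreasing in each, with $\widetilde\max(x+t,y+t)=\widetilde\max(x,y)+t$. It equals $\max(x,y)$ when $|x-y|$ exceeds a prescribed small number. The real or complex Hessian of $\widetilde\max(f,g)$ is at least a convex combination of the Hessians of $f$ and $g$.

### Part (a)

Choose $a_1\in(1,n)$ with $2/a_1<\beta$, and put
$$
a_2=\dots=a_n=\frac{n-a_1}{n-1}.
$$
All the weights are positive and $\sum a_i=n$. Define $\rho>0$ on $\mathbb C^n\setminus\{0\}$ by
$$
\sum_{i=1}^n|z_i|^2\rho^{-a_i}=1, \tag{6.1}
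$$
and set $\rho(0)=0$. This is a standard weighted Kähler cone potential; compare Gauduchon–Ornea [GO].

By the implicit function theorem, $\rho$ is smooth off the origin. It is comparable to $\max_i|z_i|^{2/a_i}$, so it is continuous at the origin. On the $z_1$-axis it equals $|z_1|^{2/a_1}$. Thus $\rho\notin C^\beta$ near $0$.

We compute the complex Hessian at a point of the unit sphere, where $\rho=1$. Put
$$
M=\sum a_i|z_i|^2,\qquad Z=(a_1z_1,\dots,a_nz_n),\qquad p=\partial_\xi\log\rho\quad(\xi\in\mathbb C^n).
$$
Applying $\partial_\xi$ and then $\partial_{\bar\xi}$ to (6.1) gives
$$
p=\frac1M\sum\bar z_i\xi_i,\qquad M\,\partial_\xi\partial_{\bar\xi}\log\rho=|\xi-pZ|^2 .
$$
Therefore
$$
\partial_\xi\partial_{\bar\xi}\rho=|p|^2+\frac1M|\xi-pZ|^2 .
$$
Consider the basis formed by $Z$ and an orthonormal basis of $z^\perp$. In this basis the form above is $\operatorname{diag}(1,M^{-1},\dots,M^{-1})$, and the determinant of the basis has modulus $M$. So on the unit sphere
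$$
(\rho_{i\bar j})>0,\qquad \det(\rho_{i\bar j})=M^{-n-1}.
$$

The dilations $D_t=\operatorname{diag}(t^{a_i/2})$ satisfy $\rho\circ D_t=t\rho$ and $|\det D_t|^2=t^n$. They therefore preserve both the positivity of $(\rho_{i\bar j})$ and its determinant. Every orbit in $\mathbb C^n\setminus\{0\}$ meets the unit sphere. Hence $\rho$ is strictly plurisubharmonic off the origin, with
$$
a_1^{-n-1}\le\det(\rho_{i\bar j})\le a_2^{-n-1}. \tag{6.2}
$$
Since $\rho$ is continuous, it is plurisubharmonic across the origin, and its Monge–Ampère measure has no atom there.

It remains to place this singularity in $X$. Take a coordinate ball $B_2\subset X$ on which $\omega=i\partial\bar\partial\varphi$. Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $\overline B_1$. For small $t>0$, the function $G=t\chi\log|z|^2$ satisfies $\omega_G>0$ on $X\setminus\{0\}$. For a large constant $N$, set
$$
u=\widetilde\max(G,\ \rho-\varphi-N)\quad\text{in }B_1,\qquad u=G\quad\text{elsewhere}.
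$$
Then $u=G$ near $\partial B_1$. Since $G\to-\infty$ at the origin, $u=\rho-\varphi-N$ near $0$.

The form $\omega_u$ is smooth and positive on $X\setminus\{0\}$, and it equals $i\partial\bar\partial\rho$ near $0$. By (6.2), $\omega_u^n=e^F\omega^n$ with $F$ bounded. Thus $u-\sup u$ solves (1.1) and is not in $C^\beta$.

Finally, smooth $F$ as in Step 5 of Section 5. The resulting $F_j$ are uniformly bounded, and their solutions converge uniformly to $u-\sup u$. So no subsequence of these solutions is bounded in $C^\beta$. ∎

**Remark.** By (6.2), this example satisfies the hypothesis of Theorem 1 with $\delta=(n+1)\log(a_1/a_2)$. Estimate (1.3) forces $\gamma\le1/(a_1-1)$, that is,
$$
\varepsilon\le\frac n{(n-1)\big(e^{\delta/(n+1)}-1\big)}.
$$
So the exponential decay of $\varepsilon$ as $\delta\to\infty$ cannot be avoided.

### Part (b)

We transplant an example of the type found by X.-J. Wang [W]. Choose $k>3$ with $k/(k-2)\le p$, and put
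$$
l=\frac k{k-1},\qquad B=\frac1{2k},\qquad A=\frac{k-2B}{k-2},\qquad D=1+A-B>1.
$$
Define $g$ on $\mathbb R^2$ by $g(0)=0$ and
$$
g(x,y)=\begin{cases}|x|^k+Ay^2|x|^{2-k},&|y|^l\le|x|^k,\\[2pt] D|y|^l+Bx^2|y|^{2-l},&|y|^l\ge|x|^k.\end{cases}
$$
Both expressions satisfy $g(t^{1/k}x,t^{1/l}y)=t\,g(x,y)$. At $(1,1)$ they have the same value and the same $x$-derivative. By Euler's relation they also have the same $y$-derivative there. By symmetry and scaling, $g\in C^{1,1}_{\rm loc}(\mathbb R^2\setminus\{0\})$.

In the first region $g_{yy}>0$. With $\zeta=y^2|x|^{2-2k}\in[0,1]$,
$$
\det D^2g=2A\big[k(k-1)-A(k-2)(k-3)\zeta\big]\ge4Ak .
$$
In the second region $g_{xx}>0$. With $\zeta=x^2|y|^{2-2l}\in[0,1]$,
$$
\det D^2g=2B\big[Dl(l-1)-B(2-l)(3-l)\zeta\big]\ge2B\Big(\frac1{k-1}-\frac1k\Big).
$$
Both determinants are also bounded above. Thus $g$ is convex, and it is locally uniformly convex off the origin. Since $0\le g\le C(|x|^k+|y|^l)$, it is differentiable at the origin. Its Alexandrov measure therefore has no atom there.

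In the first region $g_{yy}=2A|x|^{2-k}$, and
$$
\int_0^1x^{k-1+(2-k)p}\,dx=\infty.
$$
Hence $g\notin W^{2,p}$ near the origin.

Let $P=x^2+y^2$. On the disc of radius $1/4$, put $\tilde g=\widetilde\max\big(P,\ t(1+g)\big)$. Take $t>0$ small, and then take the regularization parameter small. Then $\tilde g=t(1+g)$ near $0$, and $\tilde g=P$ near the boundary circle. In between, $\tilde g$ is $C^{1,1}$ and uniformly convex. So its Alexandrov measure has a density between two positive constants.

Extend $\tilde g-P$ by zero to the unit square centred at $0$, and then periodically, to a function $U$. On $X=\mathbb C^n/(\mathbb Z+i\mathbb Z)^n$, take
$$
\omega=i\partial\bar\partial\sum_j(\operatorname{Re}z_j)^2,\qquad u=U(\operatorname{Re}z_1,\operatorname{Re}z_2).
$$
For a convex function of $\operatorname{Re}z$, the complex Monge–Ampère measure is a constant multiple of the Alexandrov measure times Lebesgue measure in $\operatorname{Im}z$. This is immediate for smooth functions and follows in general by uniform approximation. Hence
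$$
\omega_u^n=\tfrac14\det D^2(P+U)\,\omega^n=e^F\omega^n
$$
with $F$ bounded, while $u\notin W^{2,p}$. ∎
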